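\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheoremstyle{sc}{2mm}{2mm}{\itshape}{}{\scshape}{.}{.5em}{}
\theoremstyle{sc}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand\R{\mathbb{R}}
\newcommand\ep{\varepsilon}
\newcommand\sg{\varsigma}
\newcommand\mm{\mathfrak{m}}
\newcommand\sA{\mathsf{A}}
\newcommand\sB{\mathsf{B}}
\newcommand\sE{\mathsf{E}}
\newcommand\sM{\mathsf{M}}
\newcommand\br[1]{\langle #1\rangle}
\newcommand\wt{\widetilde}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\begin{document}

\centerline{\LARGE Sign uncertainty and the first zero of the Airy function}

\vskip 1.5cm

The constant $B_d$ of Bourgain, Clozel and Kahane \cite{BCK} measures how close to the origin a function on $\R^d$ and its Fourier transform can both make their last change of sign. These authors placed it between $d/2\pi e$ and $(d+2)/2\pi$, and it was recently proved that $B_d\sim d/\pi^2$ \cite{OAI}. We determine $B_d$ up to an additive error that tends to zero:
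\[
B_d=\frac d{\pi^2}+c_1d^{1/3}-c_0+o(1),\qquad c_1\approx0.5593,\quad c_0\approx1.0088 .
\]

Section 1 states the result, for both eigenvalues $\pm1$ of the Fourier transform, and turns the problem into one about bounded holomorphic functions in a strip.

When $d\to\infty$ the strip becomes a half-plane. The limit problem is solved exactly by a quadrature formula at the zeros of the Airy function (Section 2).

Carrying the quadrature formula back to dimension $d$ gives the lower bound (Section 3). Carrying back the extremal function gives the upper bound (Section 4).

In Section 5 the same functions determine the Cohn--Elkies bound for sphere packings up to a factor $1+o(1)$.
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Statement of the problem and reduction to a strip}

We write $\widehat f(Y)=\int_{\R^d}f(X)e^{-2\pi iX\cdot Y}dX$. Fix a sign $\sg=\pm$. Let $A_\sg(d)$ be the infimum of the $r$ for which there is a nonzero real radial $f\in L^1(\R^d)$ such that
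\begin{description}
\item[1)] $\widehat f=\sg f$;
\item[2)] $\int f\le0$;
\item[3)] $f(X)\ge0$ for $|X|\ge r$.
\end{description}
Then $B_d=A_+(d)^2$ \cite[\S3]{BCK}, and $A_-(d)$ is the constant of Cohn and Gon\c calves \cite[Theorem 1.4]{CG}. By a theorem of Xu \cite{Xu}, these constants do not change if $f$ is required to be a Schwartz function. So what follows also applies to the constant $\mathcal B_d$ of \cite{BCK}.

The limit $A_\pm(d)/\sqrt d\to1/\pi$ was conjectured on numerical grounds in \cite{ACHLT}. After an improvement of the lower bound by Edwin (see \cite{Ed}), it was proved by OpenAI \cite[Ch.~1, Theorem 1.2]{OAI}, together with the inequality $A_+(d)<A_-(d)$. To our knowledge no further term was known.

Let $-\alpha=-2.3381\ldots$ be the largest zero of the Airy function $\mathrm{Ai}$, and put
\begin{equation}\label{kappa}
\kappa_-=\log2+\int_0^\infty\log\Big(\frac{y\sinh^2y}{6(\sinh y-y)}\Big)\frac{\cosh y}{\sinh^2y}\,dy\approx1.8364,\qquad \kappa_+=\kappa_-+\pi .
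\end{equation}

\begin{theorem}
For every $\eta>0$, as $d\to\infty$,
\[
\pi^2A_\pm(d)^2=d+2\alpha\Big(\frac{\pi^2d}6\Big)^{1/3}-2\kappa_\pm+O(d^{-1/3+\eta}).
\]
\end{theorem}

In particular $B_{d+1}-B_d\to1/\pi^2$ and $A_-(d)^2-A_+(d)^2\to2/\pi$. Since $6<2\pi<7$, we also get $A_+(d+6)<A_-(d)<A_+(d+7)$ for all large $d$.

From \cite{OAI} we take the use of the Mellin transform with the maximum principle in a strip and, in Section 5, the use of a saddle point to prove positivity. Gaussian quadrature is a familiar tool in sign problems for polynomials and for bandlimited functions \cite{CIR,CDG,GIT}.

\medskip
\noindent\textbf{Conventions.} Throughout, $d$ is large and $0<\eta<1/2$ is fixed. We put
\[
\ep=(24\pi/d)^{1/3},\qquad \ell=\ep^2/24,\qquad \Delta=\ep^{2-\eta},\qquad R=\ep^{-\delta}.
\]
Constants do not depend on $d$. In the error terms $\ep^2R^C$ the exponent $C$ is absolute, and $\delta>0$ is fixed so small that all these terms are $o(\Delta R^{-3/2})$. We write $\br x=1+|x|$. The cutoff $0\le\chi\le1$ is smooth, even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For a function $g$ that may depend on $d$, the notation $g\in\ep^n\Sigma^m$ means that $|g^{(j)}(\xi)|\le C_j\ep^n\br\xi^{m-j}$ for all $j$.

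\medskip
\noindent\textbf{The Mellin transform.} Put $M_f(s)=\int f(X)|X|^{-s}dX$ and $\gamma(s)=\pi^{-s/2}\Gamma(s/2)$. The classical identity
\begin{equation}\label{fe}
\gamma(s)M_{\widehat f}(s)=\gamma(d-s)M_f(d-s)
\end{equation}
holds for $0<\Re s<d$ when $f,\widehat f\in L^1$. By Plancherel's theorem it holds on $\Re s=d/2$ for all radial $f\in L^2$. To remove the factors $\gamma$, define for $|\Re s|<d$
\begin{equation}\label{Theta}
\Theta(s)=r_*^{-s}\exp\int_0^\infty(\sinh su-su)\,\mm(u)\frac{du}u,\qquad
\mm(u)=\frac2{(1-e^{-2u})(e^{du}+1)},
\end{equation}
where $\log r_*=-\frac12\log\pi+\int_0^\infty\big(\frac{e^{-2u}}{2u}-\mm(u)\big)du$. Gauss's integral for $\Gamma'/\Gamma$ gives
\[
(\log\gamma\Theta)'(s)=\tfrac12\int_0^\infty(e^{su}-e^{(d-s)u})\,\mm(u)\,du ,
\]
so $\gamma\Theta$ is invariant under $s\mapsto d-s$. Moreover
\begin{equation}\label{mod}
\log\frac{|\Theta(\sigma+it)|}{\Theta(\sigma)}=-\int_0^\infty\sinh(\sigma u)(1-\cos tu)\,\mm(u)\frac{du}u,
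\end{equation}
and in particular $|\Theta(it)|=1$. We have $\mm(u)=\frac{1+u+O(u^2)}{u(e^{du}+1)}$ and
$\int_0^\infty\big(\frac{e^{-2u}}2-\frac1{e^{du}+1}\big)\frac{du}u=\frac12\log\frac d\pi$.
(Insert a factor $u^s$ and use $\sum(-1)^{n-1}n^{-s}=\frac12+\frac s2\log\frac\pi2+O(s^2)$.) Hence
\begin{equation}\label{rstar}
\log r_*=\log(\sqrt d/\pi)-(\log2)/d+O(d^{-2}).
\end{equation}

We use three proportional variables $s,p,\zeta$, and a fourth variable $P$:
\[
p=\ell s,\qquad\zeta=\ep p=\pi s/d,\qquad P=\ep^{-1}\sin\zeta .
\]
On the imaginary axis we write $p=i\xi$, $\zeta=iy$, $P=iz$, so that $y=\ep\xi$ and $z=\ep^{-1}\sinh y$. \emph{The strip} is $0\le\Re\zeta\le\pi$. For a function $Q$ on the strip, $Q^*$ is its composition with $\zeta\mapsto\pi-\zeta$. Note that $P^*=P$ and $\Re P\ge0$.

\medskip
\noindent\textbf{An outer function.} Put
\[
w(y)=12\Big(\frac1y-\frac1{\sinh y}\Big),\quad L(y)=\frac12\log\frac{w(y)}{2\sinh y},\quad
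D(\zeta)=\exp\Big(\frac1\pi\int_\R\frac{L(t)\,dt}{\sin(\zeta-it)}\Big).
\]
The function $L$ is even, $L(0)=0$ and $L\in\Sigma^1$. The real part of the kernel is the sum of the Poisson kernels of the two sides of the strip. Thus $D=D^*$ extends smoothly to the closed strip, it is positive on $[0,\pi]$, and $|D(\zeta)|\asymp e^{L(\Im\zeta)}$. On the boundary,
\[
|D(iy)|=e^{L(y)},\qquad\arg D(iy)=\frac1\pi\int_0^\infty\frac{L(y+t)-L(y-t)}{\sinh t}\,dt\in\Sigma^0 .
\]
Differentiating at $y=0$ and integrating by parts, we get $\pi D'(0)=\log2-\kappa_-$. Set
\[
\omega=D\quad(\sg=-),\qquad\omega=D\,\frac{\cos\zeta}{1+\sin\zeta}\quad(\sg=+).
\]
Then $\omega^*=-\sg\omega$, $|\omega(iy)|=e^{L(y)}$ and $\arg\omega(iy)\in\Sigma^0$. (The modulus of $\omega$ is chosen to produce the amplitude $2$ in \eqref{nu} below.) Finally let $r_0=r_*e^{\pi\omega'(0)/d}$ and $T(p)=r_0^s\Theta(s)$. By \eqref{rstar},
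\begin{equation}\label{r0}
\log r_0=\log(\sqrt d/\pi)-\kappa_\sg/d+O(d^{-2}).
\end{equation}

Write $|X|=r_0e^{\ell x}$. The \emph{profile} of a radial function $f$ is the density $\phi(x)$ of the image of $f(X)dX$ under $X\mapsto x$. Its Laplace transform is $\wt\phi(p)=\int_\R\phi(x)e^{-px}dx=r_0^sM_f(s)$.

\begin{lemma}\label{strip}
(a) If $f$ is radial, $\widehat f=\sg f$ and $\|f\|_1=1$, then $\wt\phi=TQ$, where $Q$ is continuous on the strip, holomorphic inside, $Q^*=\sg Q$ and $|Q|\le1$.

(b) Let $Q$ be continuous on the strip, holomorphic inside, real on the real axis and $O(|p|^{-2})$ at infinity. Let $f_Q$ be the real radial function with profile
\begin{equation}\label{inv}
\phi_Q(x)=\frac1{2\pi i}\int_{\Re p=\sigma}e^{xp}\,T(p)Q(p)\,dp\qquad(0\le\sigma<\pi/\ep).
\end{equation}
Then $f_Q\in L^2$ and $\widehat{f_Q}=f_{Q^*}$. If $f_Q\in L^1$, then $\int f_Q=Q(0)$.
\end{lemma}

\begin{proof}
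(a) By \eqref{fe}, $Q=M_f/\Theta$ satisfies $Q^*=\sg Q$. On the left half of the strip it is continuous, and it is $O(e^{C_d|s|^2})$ by \eqref{mod}. It is bounded by $1$ on the left side, hence on both sides. The Phragm\'en--Lindel\"of principle applies.

(b) By \eqref{mod} the integral does not depend on $\sigma$. Apply Plancherel's theorem and \eqref{fe} on the central line, and Fourier inversion on the line $\sigma=0$.
\end{proof}

\noindent\textbf{The phase.} Define the real odd function $S$ by
\[
T(i\xi)/\omega(iy)=e^{-iS(\xi)-L(y)} .
\]
The choice of $r_0$ gives $S'(0)=0$. The substitution $u=\pi t/d$ in \eqref{Theta} gives
\[
\ep S''(\xi)=24\int_0^\infty\frac{2\pi t/d}{1-e^{-2\pi t/d}}\,\frac{\sin yt}{e^{\pi t}+1}\,dt+\ep^3\frac{d^2}{dy^2}\arg\omega(iy).
\]
If the first fraction is replaced by $1$, the first term becomes $w(y)$. The sine transform maps Schwartz functions on $[0,\infty)$ boundedly into odd elements of $\Sigma^{-1}$. Therefore
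\begin{equation}\label{S}
S''(\xi)=\ep^{-1}w(y)J(y),\qquad J\text{ even},\quad J-1\in\ep^3\Sigma^0 .
\end{equation}
Since $w(y)=2y+O(y^3)$ and $w(y)\asymp y/(1+y^2)$, it follows that for $\xi>0$
\begin{equation}\label{S2}
S=\frac{\xi^3}3+O(\ep^2\br\xi^5),\qquad \xi S''\asymp\min(\xi^2,\ep^{-2}),\qquad|S^{(j+2)}|\le C_j\xi^{-j}S'' ,
\end{equation}
and $S'\asymp\ep^{-2}\log(1+y^2)$. The last estimate, together with \eqref{mod} and $\sinh u\ge u$, yields
\begin{equation}\label{Tb}
\begin{aligned}
|T(\sigma+i\xi)|&\le Ce^{-\sigma S'(\xi)}&&(0\le\sigma\le1),\\
e^{-\sigma S'(\xi)}&\le C_N(1+\sigma\xi^2)^{-N}&&(1/R\le\sigma\le1).
\end{aligned}
\end{equation}
Since $\int u^2\mm=\frac{\pi^2}{12d^2}(1+O(1/d))$, Taylor's formula in \eqref{Theta} gives
\begin{equation}\label{Tl}
T(p)=\exp\big(\omega'(0)\zeta+p^3/3+O(\ep^2\br p^5)\big)\qquad(|\zeta|\le1).
\end{equation}

For $x\ge1$ define $k=k(x)>0$ by $S'(k)=x$, and put $h=h(x)=\min(x,\ep^{-2})$. Then
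\begin{equation}\label{k}
k\ge c\sqrt x,\qquad kS''(k)\asymp h,\qquad k^{(j)}=O(kh^{-j}),
\end{equation}
and $k^2/x-1\in\ep^2\Sigma^1$ on $[1,\ep^{-2}]$. In a function of $x$, the letters $y$ and $z$ refer to $\xi=k(x)$.

\section{The limit problem}

We now allow the value $\ep=0$, meaning $T=e^{p^3/3}$, $S=\xi^3/3$, $P=p$, $\zeta=0$, $k=\sqrt x$ and $h=x$. The strip becomes the half-plane $\Re p>0$. For $G$ in the space $H^\infty$ of bounded holomorphic functions on it, define the entire function
\[
\psi_G(x)=\frac1{2\pi i}\int_{\Re p=\sigma>0}e^{xp+p^3/3}G(p)\,dp .
\]
Let $q=\sqrt{-x}$ with $\Re q\ge0$. On the line $p=q+\br x^{-1}+it$, the real part of the exponent is at most $-\frac23\Re q^3+C-(t+\Im q)^2/\br x$. Hence
\begin{equation}\label{growth}
|\psi_G(x)|\le C\|G\|_\infty\br x^{1/2}|e^{-2q^3/3}|\qquad(x\in\mathbb C).
\end{equation}

Let $\sA(x)=2^{1/3}\pi^{1/4}\mathrm{Ai}(-2^{-2/3}x)$, and define $\sB$ in the same way from $\mathrm{Bi}$. We use the following standard facts \cite[\S\S9.2, 9.7, 9.8]{DLMF}. On $\R$ we have $\sB+i\sA=\sM e^{i\theta/2}$, with $\sM>0$, $\theta'>0$ and $\theta(-\infty)=0$. The zeros of $\sA$ are the points $x_n$, $n\ge1$, where $\theta=2\pi n$, and
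\[
x_1=2^{2/3}\alpha .
\]
At $+\infty$, the function $\sM^2/2\sim(\pi x)^{-1/2}$ has an asymptotic expansion in the powers $x^{-1/2-3j}$, and $\theta-\frac23x^{3/2}-\frac\pi2$ has one in the odd powers of $x^{-3/2}$. Both can be differentiated. In the complex plane $|\sA|\le C\br x^{-1/4}|e^{-q^3/3}|$. On the large circles $\frac13|x|^{3/2}=(n+\frac14)\pi$,
\begin{equation}\label{circ}
|\sA|\ge c|x|^{-1/4}|e^{-q^3/3}|,\qquad|\sB/\sA\pm i|\le C|e^{2q^3/3}|\quad(\pm\Im x\ge0).
\end{equation}

\begin{lemma}\label{quad}
Let $\mu_0=\sum_{n\ge1}2\pi\,\theta'(x_n)^{-1}\delta_{x_n}$.

(a) If $\psi$ is entire and $|\psi|\le C\br x^{-3/2}|e^{-2q^3/3}|$, then $\int_\R\psi\,dx=\int\psi\,d\mu_0$.

(b) If $G\in H^\infty$, $\psi_G\in L^1(\R)$ and $\psi_G(x_n)=\psi_G'(x_n)=0$ for all $n$, then $\psi_G=0$.
\end{lemma}

\begin{proof}
(a) The residue of $\sB/\sA=\cot(\theta/2)$ at $x_n$ is $2/\theta'(x_n)$. Closing the contour by the upper or lower halves of the circles \eqref{circ}, we find $\mathrm{p.v.}\int\psi\,(\sB/\sA\pm i)\,dx=\pm i\int\psi\,d\mu_0$. Subtract the two identities.

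(b) By \eqref{growth} and \eqref{circ}, the entire function $\psi_G/\sA^2$ is a polynomial. No nonzero polynomial multiple of $\sA^2$ is integrable.
\end{proof}

Put $\psi_j=\sA^2/(x-x_1)^j$ for $j=0,1,2$. By Lemma \ref{quad}, $\int\psi_1=0$. This function, which changes sign only at $x_1$, is the model for the extremal functions. We shall also need $\psi_3$, the convolution of $\psi_2$ with the density $\frac1\pi\int_0^\infty e^{-xt}\frac{\sqrt t}{1+t}dt$ on $x>0$. This density has Laplace transform $1/(1+\sqrt p)$ and is of order $x^{-3/2}$ at infinity. So
\begin{equation}\label{psi3}
\psi_3>0\text{ on }\R,\qquad\psi_3(x)\ge c\br x^{-3/2}\quad(x\ge0).
\end{equation}
Write $\wt\psi_j=e^{p^3/3}G_j$, so that $G_3=G_2/(1+\sqrt p)$, and let $\Phi(p)=p^3/3+x_1p$.

\begin{lemma}\label{G}
We have $G_2(0)=G_3(0)>0$ and
\begin{equation}\label{G1}
G_1(p)=-\int_0^pe^{\Phi(t)-\Phi(p)}t^{-1/2}dt .
\end{equation}
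Near $0$, the functions $G_1,G_2,G_3$ are holomorphic in $\sqrt p$. At infinity in $\Re p\ge0$ they have differentiable asymptotic expansions in powers of $p^{-1/2}$, with
\[
G_1=-p^{-5/2}+O(p^{-9/2}),\qquad G_2\sim p^{-9/2},\qquad G_3\sim p^{-5}.
\]
\end{lemma}

\begin{proof}
The equation $\psi_0'''+x\psi_0'+\frac12\psi_0=0$ shows that $G_0$ is a multiple of $p^{-1/2}$. Letting $p\to0$ and using $\psi_0=\frac12\sM^2(1-\cos\theta)$, we get $G_0=p^{-1/2}$. For $j=1,2$, the relation $(x-x_1)\psi_j=\psi_{j-1}$ reads $(e^\Phi G_j)'=-e^\Phi G_{j-1}$. Since $G_j(0)=\int\psi_j$, this gives \eqref{G1}, the behaviour at $0$, and the continuation to $|\arg p|<\pi$.

Next, $e^\Phi G_j=e^{x_1p}\wt\psi_j$ tends to $0$ along $\Re p=1$. Hence, successively for $j=1,2$,
\[
G_j(p)=\int_p^{\infty e^{i\pi/3}}e^{\Phi(t)-\Phi(p)}G_{j-1}(t)\,dt .
\]
Let $p$ be large with $0\le\arg p\le7\pi/12$. Let $t^3-p^3$ run along the ray of argument $3\pi/4$ if $\arg p\le\pi/3$, and of argument $5\pi/4$ otherwise. On this path $|t|\ge c|p|$ and $\Re(\Phi(t)-\Phi(p))\le-c|t^3-p^3|$. Repeated integration by parts gives the expansions, starting with $-G_{j-1}/\Phi'$. Conjugation and Cauchy's estimates finish the proof.
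\end{proof}

The next lemma compares $\ep>0$ with $\ep=0$, uniformly in $x$. Consider the oscillatory integral
\[
I_\ep(x)=\frac1{2\pi}\int_\R e^{i(x\xi-S(\xi))}a_\ep(\xi)\,d\xi,\qquad a_\ep\in\Sigma^{1/2},\quad a_\ep(-\xi)=\overline{a_\ep(\xi)} .
\]
Assume that $a_\ep-a_0=O(\ep^2)$ on $[-1,1]$ and that, for some $m\le0$, we have on $[1,\infty)$
\[
a_\ep=\sqrt{2\pi S''}\,b_\ep,\qquad b_\ep\in\Sigma^m,\qquad b_\ep-b_0\in\ep^2\Sigma^{m+2}.
\]

\begin{lemma}\label{sp}
We have $I_\ep=O(1)$ for $x\le0$, and $I_\ep=I_0+O(\ep^2R^7)$ for $|x|\le2R$. There is $b_*\in\Sigma^{m-3}$, depending only on $b_0$, such that
\[
I_\ep(x)=2\Re\Big(e^{i(xk-S(k)-\pi/4)}(b_\ep+b_*)(k)\Big)+O(\ep^2x^{m/2}+x^{-N})
\]
for large $x$ and every $N$, including when $\ep=0$. For $\ep>0$ and $x\ge R$, the error is therefore $O(\ep^2x^{m/2})$.
\end{lemma}

\begin{proof}
Use a smooth partition of unity. For large positive $x$, two of its pieces are supported in $1/2<|\xi|/k<2$ and equal $1$ on $2/3\le|\xi|/k\le3/2$. The others are dyadic, with $\br\xi\asymp K$. On these, for large $|x|$, \eqref{S2} gives $|x-S'|\ge c\min(K^2,\ep^{-2})$, and also $|x-S'|\ge|x|/2$ if $K\le c|x|^{1/2}$. By integration by parts, each contributes $O((K+|x|)^{-N})$. This also proves the first assertion, the case of bounded $x$ being similar. When $|x|\le2R$, the pieces with $K\ge R$ contribute $O(R^{-N})$ for the same reason. On the remaining pieces the integrands for $\ep$ and $0$ differ by $O(\ep^2R^6)$. This proves the second assertion.

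Near $\xi=k$, put $\xi=kt$ and $\lambda=k^2S''(k)\asymp kh$. The phase is $xk-S(k)-\lambda\varphi(t)$, where $\varphi(1)=\varphi'(1)=0$ and $\varphi''(t)=S''(kt)/S''(k)$. By \eqref{S2}, $\varphi$ is bounded in $C^\infty[\frac12,2]$ and $\varphi''\ge c$. Stationary phase \cite[Theorem 7.7.5]{H} thus applies uniformly, and gives the contribution
\[
e^{i(xk-S(k)-\pi/4)}\Big(b_\ep(k)+\sum_{1\le j<2N}(i\lambda)^{-j}\beta_{j,\ep}(k)+O(\lambda^{-2N})\Big).
\]
Here $\beta_{j,\ep}$ is a linear form in the $k^nb_\ep^{(n)}(k)$, whose coefficients are universal real polynomials in the $k^nS^{(n+2)}(k)/S''(k)$. Compare the $j$th term with its value for $\ep=0$ at the same $k$. If $k\le1/\ep$, they differ by $O(\ep^2k^{m+2-3j})$, by \eqref{S}. If $k\ge1/\ep$, both are $O(\ep^2k^{m-1})$. It remains to take for $b_*$ an asymptotic sum of the terms $j\ge1$ for $\ep=0$.
\end{proof}

To check the hypotheses we shall use the following remark. If $g\in\Sigma^m$ with $m<0$, then as functions of $\xi\ge1$,
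\begin{equation}\label{comp}
g(z)\in\Sigma^m,\qquad g(z)-g(\xi)\in\ep^2\Sigma^{m+2}.
\end{equation}
Indeed $z/\xi=\sinh y/y$ is even in $y$ and equals $1$ at $0$. For $y\ge1$, the powers of $y$ produced by differentiation are absorbed by $(\sinh y/y)^m$.

\section{Lower bound}

Let $f$ be as in Lemma \ref{strip}(a), with profile $\phi$. Formula \eqref{inv} holds for $1/R\le\sigma\le1$. Taking $\sigma=1$ and $\sigma=1/R$, we get from \eqref{Tb}
\begin{equation}\label{phib}
|\phi(x)|\le Ce^x,\qquad|\phi(x)|+|\phi'(x)|\le CR\quad(x\le3R).
\end{equation}
We look for a positive measure close to $\mu_0$ that integrates $\phi$ almost exactly. By Poisson's formula, $\mu_0=\sum_{n\in\mathbb Z}e^{in\theta}$. For large $x$, the terms $|n|\ge2$ oscillate too fast to interact with $\phi$. The terms $n=\pm1$ do interact, and we shall match them with a function exactly orthogonal to $\phi$.

Fix $N\ge2$ with $R^{2-N}\le\ep^2$. For real coefficients $H_j$ to be chosen, put
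\[
H(p)=\sum_{j=0}^{2N}H_j(1+p)^{1/2-j},\qquad
\nu_\ep(x)=\frac1{2\pi i}\int_{\Re p=0}e^{-xp}\,\frac{\omega(\zeta)H(P)}{T(p)\,(1+\sin\zeta)^{\ep}}\,dp .
\]
The function $Q\,\omega\,H(P)(1+\sin\zeta)^{-\ep}$ decays exponentially in the strip and changes sign under $*$. Moving the contour to the central line, we obtain
\begin{equation}\label{orth}
\int\phi\,\nu_\ep\,dx=0 .
\end{equation}

After the change $\xi\mapsto-\xi$, the function $\nu_\ep$ has the form $I_\ep$. By \eqref{S} and the definition of $L$,
\[
b_\ep(\xi)=b_0(z)\,(1-i\sinh y)^{-\ep}J^{-1/2},\qquad b_0(\xi)=H(-i\xi)/\sqrt{4\pi\xi}.
\]
As a function of $\xi$, $(1-i\sinh y)^{-\ep}$ lies in $\Sigma^0$ and in $1+\ep^2\Sigma^1$. By \eqref{comp}, Lemma \ref{sp} applies with $m=0$.

The proof of that lemma shows that $(1+p)^{1/2-j}$ contributes to $e^{-i\pi/4}(b_0+b_*)(k)$ the product of $i$ with a real power series in $1/(ik)$, starting exactly in degree $j$. The expansion of $e^{i\theta(k^2)-2ik^3/3}$ is also $i$ times a real series in $1/(ik)$. Solving a triangular system, we choose the real numbers $H_j$ so that
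\[
e^{i(2k^3/3-\pi/4)}(b_0+b_*)(k)=e^{i\theta(k^2)}+O(k^{-2N}).
\]
Then $\nu_0=2\cos\theta+O(x^{-N})$ at $+\infty$, and $b_0$ is a constant plus an element of $\Sigma^{-3}$. By \eqref{comp}, $b_\ep+b_*=(1-i\sinh y)^{-\ep}(b_0+b_*)+O(\ep^2)$. Consequently
\begin{equation}\label{nu}
\nu_\ep=2\tau\cos\theta_\ep+O(\ep^2)\qquad(x\ge R),
\end{equation}
where, for $x\ge1$,
\[
\tau(x)=(\cosh y)^{-\ep}\chi(\ep^2y),\qquad
\theta_\ep(x)=xk-S(k)+\theta(k^2)-\tfrac23k^3+\ep\arctan\sinh y .
\]
The cutoff in $\tau$ costs only $O(e^{-1/\ep})$. By \eqref{k},
\begin{equation}\label{th}
\theta_\ep'=k+O(1/h),\qquad\theta_\ep^{(j+1)}=O(kh^{-j}),\qquad\tau^{(j)}=O(h^{-j}).
\end{equation}
On $[1,3R]$, the functions $\theta_\ep-\theta$, $\theta_\ep'-\theta'$ and $1-\tau$ are $O(\ep^2R^C)$. In particular $\theta_\ep'>0$ on $[1,\infty)$. Let $x_{n,\ep}$ be the point where $\theta_\ep=2\pi n$, and define the positive measure
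\[
\mu_\ep=\sum_{n\ge1}\frac{2\pi\,\tau(x_{n,\ep})}{\theta_\ep'(x_{n,\ep})}\,\delta_{x_{n,\ep}}+(1-\tau)\mathbf 1_{x\ge R}\,dx .
\]

\begin{proposition}\label{aq}
We have $\int\phi\,d\mu_\ep=\int\phi\,dx+O(\ep^2R^C)$, uniformly in $f$.
\end{proposition}

\begin{proof}
Let $\Lambda_\ep=\mu_\ep-(1+\nu_\ep)dx$ and $\chi_R(x)=\chi(x/R)$. By \eqref{orth}, we must estimate $\int\phi\,d\Lambda_\ep$.

\emph{Step 1: the range $|x|\ge R$.} We claim that
\begin{equation}\label{far}
\int(1-\chi_R)\,\phi\,d\Lambda_\ep=O(\ep^2).
\end{equation}
The range $x\le-R$ contributes $O(e^{-R})$, by \eqref{phib}. On $x>R$, Poisson's formula and \eqref{nu} give
\[
\Lambda_\ep=\tau\sum_{|n|\ge2}e^{in\theta_\ep}+O(\ep^2),
\]
and the last term is harmless because $\|\phi\|_1=1$.

Cover the support of $\tau$ in $[R,\infty)$, with bounded overlap, by intervals of length $ch$ on which $k$ and $\theta_\ep'$ lie between $0.9K$ and $1.1K$ for some $K$. On such an interval $ch^{1/2}\le K\le Ch^{3/2}$. Let
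\[
\Pi(\xi)=\pi^{-1/2}\int_{-1.3K}^{1.3K}e^{-(\xi-t)^2}dt .
\]
In \eqref{inv}, with $\sigma$ a small constant, insert $1=\Pi(-ip)+(1-\Pi(-ip))$, and move the first part to $\Re p=0$. In the second part, the range $|\xi|\le1.2K$ contributes $O(Ke^{\sigma x-cK^2})$, where $x\le CK^2$. For $|\xi|\ge1.2K$ we use \eqref{Tb} and $S'(\xi)-x\ge ch\log(|\xi|/1.1K)$. Thus, on our interval,
\[
\phi(x)=\frac1{2\pi}\int_{|\xi|\le1.5K}\Pi(\xi)\,\wt\phi(i\xi)\,e^{ix\xi}d\xi+O(Ke^{-ch}).
\]
The measure $\tau\sum_{|n|\ge2}e^{in\theta_\ep}$ has total variation $O(h)$ there, so the remainder is negligible. For $|n|\ge2$ and $|\xi|\le1.5K$ we have $|n\theta_\ep'+\xi|\ge0.15|n|K$. Insert a smooth partition of unity subordinate to the intervals, and integrate by parts in $x$ using \eqref{th}. Each interval contributes $O(h^{-M})$ for every $M$. There are $O(1)$ intervals for each dyadic size $R\le h<\ep^{-2}$, and $O(\log(1/\ep))$ with $h=\ep^{-2}$. This proves \eqref{far}.

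\emph{Step 2: the limit problem.} We claim that
\begin{equation}\label{loc0}
\Big|\int\chi_R\,\psi_G\,d\Lambda_0\Big|\le CR^{2-N}\|G\|_\infty\qquad(G\in H^\infty).
\end{equation}
Replace $G$ by $G(p+1/n)e^{-\sqrt{1+p}/n}$ and let $n\to\infty$. We may thus assume that $G$ and its derivatives decay rapidly in the closed half-plane. Then $\int\psi_G\nu_0=\frac1{2\pi i}\int GH\,dp=0$. Also $x^2\psi_G$ corresponds to $(\partial_p+p^2)^2G\in H^\infty$, so Lemma \ref{quad}(a) applies to $\psi_G$, by \eqref{growth}. Hence $\int\psi_G\,d\Lambda_0=0$.

Now Step 1 is valid with $\ep=0$, $\tau=1$ and the same $R$. Its treatment of $x\le-R$ and of the terms $|n|\ge2$ uses only \eqref{Tb} and $\|G\|_\infty$. The remainder $\nu_0-2\cos\theta=O(x^{-N})$ contributes $O(R^{2-N}\|G\|_\infty)$, by \eqref{growth}. This proves \eqref{loc0}.

\emph{Step 3: comparison on $|x|\le2R$.} Regard $Q_1=e^{\omega'(0)\zeta+\zeta^2}Q$ as a function of $\zeta$, and put
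\[
F(\zeta)=\frac1{2\pi i}\int_{\Re t=1}\frac{Q_1(t)}{t-\zeta}\,dt\quad(\Re\zeta<1),\qquad
G=Q_1-F+F(0)+\frac{F'(0)\zeta}{1+\zeta}.
\]
The function $F$ is bounded on $\Re\zeta\le1/2$. The function $Q_1-F$ is a Cauchy integral over $\Re t=0$, so it extends to $\Re\zeta>0$ and is bounded on $\Re\zeta\ge1/2$. Hence $G$, as a function of $p$, satisfies $\|G\|_\infty\le C$. Moreover $G-Q_1=O(|\zeta|^2)$ for small $\zeta$.

By \eqref{Tl}, $TQ-e^{p^3/3}G=O(\ep^2R^5)$ for $\Re p=1/R$ and $|\Im p|\le R$. The rest of this line is negligible by \eqref{Tb}. So $\phi-\psi_G=O(\ep^2R^6)$ for $x\le2R$. As $\chi_R\Lambda_0$ has total variation $O(R)$, \eqref{loc0} gives $\int\chi_R\,\phi\,d\Lambda_0=O(\ep^2R^C)$.

Finally, on this range the nodes and weights of $\mu_\ep$ and $\mu_0$ differ by $O(\ep^2R^C)$. So do the densities of $\Lambda_\ep$ and $\Lambda_0$, by Lemma \ref{sp}. With \eqref{phib} we get $\int\chi_R\,\phi\,d\Lambda_\ep=O(\ep^2R^C)$, and it remains to add \eqref{far}.
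\end{proof}

\begin{proposition}\label{low}
For large $d$, $A_\sg(d)\ge r_0e^{\ell(x_1-\Delta)}$.
\end{proposition}

\begin{proof}
Otherwise, for a sequence of dimensions, there are profiles $\phi$ as above with $\int\phi\le0$ and $\phi\ge0$ on $[x_1-\Delta,\infty)$. This half-line contains the support of $\mu_\ep$, since $x_{1,\ep}=x_1+o(\Delta)$. By Proposition \ref{aq}, $\phi(x_{n,\ep})=o(\Delta)$ for each fixed $n$.

Along a subsequence, $Q$ converges locally uniformly in $\Re p>0$ to some $G\in H^\infty$. By \eqref{Tb} and \eqref{Tl}, $\phi\to\psi=\psi_G$ locally in $C^1$. By Fatou's lemma $\psi$ is integrable. The negative part of $\phi$ has mass at least $1/2$, lies in $x\le x_1$, and is dominated by $Ce^x$. Hence $\psi\ne0$.

On the other hand, $\psi\ge0$ on $[x_1,\infty)$ and $\psi(x_n)=0$ for all $n$. So $\psi'(x_n)=0$ for $n\ge2$, and $\psi'(x_1)\ge0$. But $\phi(x_{1,\ep})-\phi(x_1-\Delta)\le o(\Delta)$, which gives $\psi'(x_1)\le0$. By Lemma \ref{quad}(b), $\psi=0$, a contradiction.
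\end{proof}

\section{Upper bound}

For $j=1,2,3$ put
\[
U_j=G_j(P)\cos\zeta/\omega(\zeta).
\]
These functions are holomorphic in the strip, and $U_j^*=\sg U_j$. By Lemma \ref{G} they are bounded, and they are $O(\ep^{5/2}e^{-|\Im\zeta|/2})$ for $|\Im\zeta|\ge1$. So Lemma \ref{strip}(b) applies to them.

With Section 5 in mind, we allow a factor $g$, equal to $1$ or to $g_\pm(y)=\frac12(1\pm1/\cosh y)$. Consider
\[
\phi_j^g(x)=\frac1{2\pi}\int_\R e^{i(x\xi-S(\xi))}g(y)\,e^{-L(y)}\cosh y\;G_j(iz)\,d\xi .
\]
Thus $\phi_j^1=\phi_{U_j}$, and for $\ep=0$ the integral is $g(0)\psi_j$. Split it by the cutoff $\chi(2\xi)$.

The low-frequency part is the Fourier transform of $\beta+(i\xi)^{1/2}\beta_1$, where $\beta,\beta_1\in C_c^\infty$ differ by $O(\ep^2)$ in $C^\infty$ from their values for $\ep=0$. So this part differs from its value for $\ep=0$ by $O(\ep^2\br x^{-3/2})$.

The other part has the form $I_\ep$. When $g=1$, \eqref{S} gives
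\[
b_\ep(\xi)=\Xi\,\xi^{-3}z^3b_0(z)\,J^{1/2},\qquad b_0(\xi)=\frac{G_j(i\xi)}{\sqrt{4\pi\xi}},\qquad
\Xi=\frac{2\xi^3\cosh y}{z^2S''(\xi)} .
\]
In general $b_\ep$ is multiplied by $g$. We have $g\Xi\in\Sigma^0$ and $g\Xi-g(0)\in\ep^2\Sigma^2$. By Lemma \ref{G}, $\xi^3b_0$ is a constant (zero if $j>1$) plus an element of $\Sigma^{-2}$. By \eqref{comp}, Lemma \ref{sp} applies, with $m=-3$ for $j=1$ and $m=-5$ for $j=2,3$. We obtain
\begin{equation}\label{near}
\begin{aligned}
\phi_j^g&=g(0)\psi_j+O(\ep^2R^7)&&(|x|\le R,\ j=1,2,3),\\
\phi_j^1&=\psi_j+O(x^{-5/2}+\ep^2x^{-3/2})&&(x\ge R,\ j=2,3),
\end{aligned}
\end{equation}
and $\phi_1^g=O(x^{-3/2})$ for $x\ge R$.

For $j=1$ we need more. For large $x$,
\[
\psi_1=\sE\,(1-\cos\theta),\qquad\sE=\frac{\sM^2}{2(x-x_1)}\in\pi^{-1/2}x^{-3/2}+\Sigma^{-5/2}.
\]
Compare this with our decomposition for $g=1$ and $\ep=0$. By uniqueness of asymptotic expansions, the low-frequency part is $\sE(x)$ and $2|b_0+b_*|(k)=\sE(k^2)$, up to rapidly decreasing terms. For $\ep>0$, \eqref{comp} gives
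\[
gb_\ep+g(0)b_*=g\Xi\,(b_0+b_*)+O(\ep^2k^{-3}).
\]
So for $x\ge R$, up to $O(\ep^2x^{-3/2})$, the function $\phi_1^g$ is $g(0)\sE(x)$ plus an oscillation of amplitude $g\Xi\,\sE(k^2)$. In the difference of these two quantities, the part of $\sE$ of order $-5/2$ contributes $O(\ep^2x^{-3/2})$. Indeed, for $x\le\ep^{-2}$ we have $k^2/x=1+O(\ep^2x)$ and $g\Xi=g(0)+O(\ep^2x)$, while for larger $x$ we have $x^{-5/2}\le\ep^2x^{-3/2}$. Hence
\begin{equation}\label{env}
\phi_1^g+v_g\ge-C\ep^2x^{-3/2}\qquad(x\ge R),
\end{equation}
where $v_g=0$ for $x\le1$ and
\[
v_g(x)=\pi^{-1/2}(1-\chi(x))\big(g(y)\,\Xi(k)\,k^{-3}-g(0)x^{-3/2}\big)\qquad(x\ge1).
\]

We have $v_g\in\ep^2\Sigma^{-1/2}\cap\Sigma^{-3/2}$. For $x\le\ep^{-2}$ this follows from $k^2/x-1\in\ep^2\Sigma^1$. For $x\ge\ep^{-2}$, $g\,\Xi\,k^{-3}$ is $\ep^3$ times a function of $\ep^2x$ that decays rapidly with all its derivatives.

The essential point is that $dx=S''(k)\,dk$, so that $\Xi\,k^{-3}dx=2\,dz/z^2$. For $g=1$ the integral of $v_g$ over $[2,\infty)$ therefore reduces to a boundary term, and $z=\sqrt2+O(\ep^2)$ at $x=2$. For $g=g_-$ we have $2g_-\,dz/z^2=\ep\,dy/(1+\cosh y)$. Since $v_1=v_{g_+}+v_{g_-}$, we find
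\begin{equation}\label{mass}
\int v_1=O(\ep^2),\qquad\int v_{g_\pm}=\mp\frac\ep{\sqrt\pi}+O(\ep^2).
\end{equation}

Next we realize $v=v_g$ approximately as a profile. Lemma \ref{strip}(b) applies to its Laplace transform $\wt v$, and
\begin{equation}\label{vv}
\phi_{\wt v}=v+O(\ep^2\br x^{-3/2}),\qquad\phi_{\wt v^*}=O(\ep^2\br x^{-3/2}),\qquad\wt v^*(0)=O(\ep^2).
\end{equation}
To see this, note that the derivatives of $T(i\xi)$ have uniformly polynomial growth and that $T(0)=1$. The low-frequency part of $\phi_{\wt v}-v$ is the convolution of $v'=O(\ep^2\br x^{-3/2})$ with the inverse Fourier transform of $\chi(\xi)(T(i\xi)-1)/i\xi$, which is bounded in the Schwartz space. For the other part, $(1-\chi(\xi))\wt v(i\xi)$ is $O(\ep^2)$ in the Schwartz space, because $v\in\ep^2\Sigma^{-1/2}$. Lastly $e^{-\pi x/\ep}v(x)$ is exponentially small in the Schwartz space, which gives the assertions on $\wt v^*$.

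Now take
\[
Q=U_1+\Delta(U_3-2U_2)+\wt v_1+\sg\,\wt v_1^{\,*}.
\]
The profile $\phi_Q$ is $O(x^{-3/2})$ at $+\infty$, and $O(e^x)$ by \eqref{Tb}. So $f_Q\in L^1$, $\widehat{f_Q}=\sg f_Q$, and
\[
\int f_Q=Q(0)=-\Delta G_2(0)+O(\ep^2)<0 .
\]
For $x_1+2\Delta\le x\le R$, \eqref{psi3}, \eqref{near} and \eqref{vv} give
\[
\phi_Q=(x-x_1-2\Delta)\psi_2+\Delta\psi_3+O(\ep^2R^7)>0 .
\]
For $x\ge R$, using also \eqref{env}, we get $\phi_Q\ge(c\Delta-C\Delta/R-C\ep^2)x^{-3/2}>0$. We have proved:

\begin{proposition}\label{up}
For large $d$, $A_\sg(d)\le r_0e^{\ell(x_1+2\Delta)}$.
\end{proposition}

Since $d\ell=\pi/\ep$, we have $d\ell x_1=\alpha(\pi^2d/6)^{1/3}$. Propositions \ref{low} and \ref{up} and \eqref{r0} give
\begin{equation}\label{final}
d\log\frac{\pi A_\sg(d)}{\sqrt d}=\alpha\Big(\frac{\pi^2d}6\Big)^{1/3}-\kappa_\sg+O(\ep^{1-\eta}).
\end{equation}
Multiplying by $2/d$ and exponentiating proves Theorem 1.

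\section{An application to the Cohn--Elkies bound}

Consider the real radial $f$ with $f,\widehat f\in L^1(\R^d)$, $\widehat f\ge0$, $\widehat f(0)>0$, and $f(X)\le0$ for $|X|\ge r$. The bound of Cohn and Elkies \cite{CE} for the density of sphere packings is
\[
\mathrm{CE}_d=\inf_{f,r}\ \frac{f(0)}{\widehat f(0)}\,V_d(r/2),
\]
where $V_d(r)$ is the volume of a ball of radius $r$. After a dilation, $f(0)=\widehat f(0)$. Then $\widehat f-f$ satisfies 1)--3) with $\sg=-$. It is nonzero, since $f$ and $\widehat f$ cannot both have compact support. This gives the known inequality
\begin{equation}\label{CElow}
\mathrm{CE}_d\ge V_d(A_-(d)/2),
\end{equation}
which is conjectured to be an equality \cite{CE,CG}. By \cite[Ch.~1, Theorem 1.1]{OAI}, $\mathrm{CE}_d=(e/2\pi)^{d/2}e^{o(d)}$. We do not prove the conjecture, but we show that the ratio of the two sides of \eqref{CElow} tends to $1$, and we identify the factor $e^{o(d)}$.

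\begin{theorem}
For every $\eta>0$, both $\mathrm{CE}_d$ and $V_d(A_-(d)/2)$ are equal to
\[
\frac{e^{-\kappa_-}}{\sqrt{\pi d}}\Big(\frac e{2\pi}\Big)^{d/2}\exp\Big(\alpha\Big(\frac{\pi^2d}6\Big)^{1/3}\Big)\big(1+O(d^{-1/3+\eta})\big).
\]
\end{theorem}

This is a statement about the linear program. For the packing density itself, Zubrilina \cite{Z} has recently obtained an exponentially smaller bound.

\begin{proof}
The formula for $V_d(A_-(d)/2)$ follows from \eqref{final} and Stirling's formula. By \eqref{CElow}, it remains to bound $\mathrm{CE}_d$ from above. Take $\sg=-$, write $v_\pm=v_{g_\pm}$, and let $f=f_Q$, where
\begin{align*}
Q&=-\frac{1+\cos\zeta}{2D}\,G_1(P)-\Delta U_3-\wt v_++\wt v_-^{\,*},\\
Q^*&=-\frac{1-\cos\zeta}{2D}\,G_1(P)+\Delta U_3+\wt v_--\wt v_+^{\,*}.
\end{align*}
On the imaginary axis the first terms are $-g_+U_1$ and $g_-U_1$. As in Section 4, the estimates \eqref{near}--\eqref{vv} give the following for large $d$.
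\begin{itemize}
\item The functions $f$ and $\widehat f=f_{Q^*}$ are bounded in $L^1$, and $|\phi_Q|\le Ce^x$.
\item Both $\widehat f(0)=Q(0)$ and $f(0)=Q^*(0)$ equal $\ep/\sqrt\pi+O(\Delta)$.
\item We have $\phi_Q\le0$ on $[x_1,\infty)$, and $\phi_{Q^*}>0$ on $[-M,\infty)$ for each fixed $M$.
\end{itemize}
If $\widehat f\ge0$ everywhere, then $\mathrm{CE}_d\le(1+O(\Delta/\ep))V_d(r_0e^{\ell x_1}/2)$, which is the required bound. Suppose instead that $\widehat f(X)<0$ for a sequence of dimensions and of points $X$. By the third item, $x\to-\infty$. Passing to a subsequence, we have two cases.

\emph{First case: $|X|$ is bounded.} The law of a coordinate on the sphere of radius $\sqrt d$ is within $O(1/d)$ of the standard Gaussian law in total variation \cite{DF}. Hence
\[
\widehat f(X)=\int\phi_Q(t)\,\Omega(t)\,dt+O(\ep^3),\qquad\Omega(t)=\exp(-2\pi^2|X|^2r_0^2e^{2\ell t}/d).
\]
The function $\Omega$ is nonincreasing, $|\Omega'|\le C\ep^2$ and $\Omega(x_1)\ge c$. The product $\phi_Q\,(\Omega-\Omega(x_1))$ is nonnegative on $[x_1,\infty)$, and its integral over $(-\infty,x_1]$ is $O(\ep^2)$. So $\widehat f(X)\ge cQ(0)-C\ep^2>0$, a contradiction.

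\emph{Second case: $|X|\to\infty$.} We use the variable $s=\sigma+it$ and put $\Psi=\log\Theta$. Up to a positive factor, $\widehat f(X)$ is
\begin{equation}\label{sad}
\int_\R|X|^{it}\,\frac{\Theta(\sigma+it)}{\Theta(\sigma)}\,Q^*(\sigma+it)\,dt .
\end{equation}
Choose $\sigma\in(0,d)$ with $\Psi'(\sigma)=-\log|X|$, that is,
\[
\int_0^\infty(\cosh\sigma u-1)\,\mm(u)\,du=\log(r_*/|X|).
\]
The left side increases from $0$ to $\infty$. It is $O(\ell)$ if $\ell\sigma=O(1)$, and it is at least $\frac12\log d-O(1)$ if $d-\sigma=O(1)$. As $x\to-\infty$ and $|X|\to\infty$, we must have $\ell\sigma\to\infty$ and $d-\sigma\to\infty$. Put $\rho=\min(\sigma,d-\sigma)$. From $u\,\mm(u)\asymp(1+u)e^{-du}$ we get
\[
\Psi''(\sigma)\asymp\rho/(d-\sigma)^2,\qquad|\Psi'''(\sigma+it)|\le C\Psi''(\sigma)/\rho,\qquad\rho^2\Psi''(\sigma)\to\infty .
\]
Keeping only $u\le1/(d-\sigma)$ in \eqref{mod}, we also get
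\[
|\Theta(\sigma+it)|/\Theta(\sigma)\le\big(1+t^2/(d-\sigma)^2\big)^{-c\rho}\le C_M\big(1+t^2\Psi''(\sigma)\big)^{-M}
\]
for every $M$. We claim that $Q^*(\sigma)>0$ and
\begin{equation}\label{slow}
|Q^*(s)|\le CQ^*(\sigma)(1+|\Im s|/\rho)^3\qquad(|\Re s-\sigma|\le\rho/2).
\end{equation}
Granting this, Cauchy's estimate gives $Q^*(\sigma+it)/Q^*(\sigma)=1+O(|t|/\rho)$ for $|t|\le\rho/4$. Rescale $t$ by $\Psi''(\sigma)^{-1/2}$. By dominated convergence, \eqref{sad} is asymptotic to $Q^*(\sigma)\sqrt{2\pi/\Psi''(\sigma)}>0$, again a contradiction.

It remains to prove the claim. Let $\zeta_0$ and $P_0\asymp\ell\rho$ be the values of $\zeta$ and $P$ at $\sigma$, and put
\[
Z=\zeta_0^2P_0^{1/2}\br{P_0}^{-3},\qquad Z'=\Delta\br{P_0}^{-5}.
\]
If $\sigma\le d/2$, then $P_0\to\infty$ and $Z\asymp\ep^2P_0^{-1/2}$. In all cases $Z\ge c\ep^{5/2}$.

By Lemma \ref{G}, the first term of $Q^*(\sigma)$ is positive and of order $Z$. The second is $O(Z')$. It is positive and of order $Z'$ if $\zeta_0\le\pi/3$, while $Z'/Z\le C\Delta/\ep\to0$ if $\zeta_0\ge\pi/3$. For the last two terms we use
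\[
|\wt v_\pm(p)|\le C\ep^2(\Re p)^{-1/2}e^{-\Re p}.
\]
It shows that they are $O(\ep^2P_0^{-1/2}e^{-cP_0})$ throughout $|\Re s-\sigma|\le\rho/2$. This is $o(Z)$ if $\sigma\le d/2$, and $O(Z/\rho)$ otherwise. Hence $Q^*(\sigma)\asymp Z+Z'$.

In the same region $|P|\ge cP_0$. Where $|\Im\zeta|\le1$, both $|P|/P_0$ and $|\zeta|/\zeta_0$ are $O(1+|\Im s|/\rho)$, so Lemma \ref{G} bounds the first two terms as in \eqref{slow}. Where $|\Im\zeta|\ge1$, these terms are $O(\ep^{5/2})=O(Z)$. This proves \eqref{slow} and the theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACHLT} N. Afkhami-Jeddi, H. Cohn, T. Hartman, D. de Laat and A. Tajdini, \emph{High-dimensional sphere packing and the modular bootstrap}, J. High Energy Phys. (2020); arXiv:2006.02560.

\bibitem{BCK} J. Bourgain, L. Clozel and J.-P. Kahane, \emph{Principe d'Heisenberg et fonctions positives}, Ann. Inst. Fourier 60 (2010), 1215--1232.

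\bibitem{CIR} E. Carneiro, T. Ismoilov and A. P. Ramos, \emph{Sign uncertainty and de Branges spaces}, arXiv:2408.01186.

\bibitem{CDG} H. Cohn, D. Dong and F. Gon\c calves, \emph{Sign uncertainty principles and low-degree polynomials}, Proc. Amer. Math. Soc. Ser. B 11 (2024).

\bibitem{CE} H. Cohn and N. Elkies, \emph{New upper bounds on sphere packings I}, Ann. of Math. 157 (2003), 689--714.

\bibitem{CG} H. Cohn and F. Gon\c calves, \emph{An optimal uncertainty principle in twelve dimensions via modular forms}, Invent. Math. 217 (2019), 799--831.

\bibitem{DF} P. Diaconis and D. Freedman, \emph{A dozen de Finetti-style results in search of a theory}, Ann. Inst. H. Poincar\'e Probab. Statist. 23 (1987), 397--423.

\bibitem{Ed} R. Edwin, \emph{Fourier inequalities and sign uncertainty II}, arXiv:2611.08224.

\bibitem{GIT} D. V. Gorbachev, V. I. Ivanov and S. Yu. Tikhonov, \emph{Uncertainty principles for eventually constant sign bandlimited functions}, arXiv:1904.11328.

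\bibitem{H} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.

\bibitem{DLMF} \emph{NIST Digital Library of Mathematical Functions}, Chapter 9.

\bibitem{OAI} OpenAI, \emph{Ten advances in mathematics and theoretical computer science}, preprint, 2026.

\bibitem{Xu} Z. Xu, \emph{Regularity and sharp constants in the Fourier sign uncertainty principle}, arXiv:2612.29909.

\bibitem{Z} N. Zubrilina, \emph{Beyond Cohn--Elkies}, arXiv:2612.31342.

\end{thebibliography}

\end{document}
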